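\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\ }
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ve}{\varepsilon}
\begin{document}

\begin{center}
{\bf Curves of all genera on Calabi--Yau complete intersections, mirror symmetry,\\
and the third singular point of the Picard--Fuchs equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{Introduction and statement of the result.}
Mirror symmetry predicts that the curves on a Calabi--Yau threefold are counted by the periods of a mirror family. For the intersection of two cubics in $\PP^5$, Libgober and Teitelbaum [LT] constructed such a family and showed that its Yukawa coupling gives the number of lines. The corresponding statement for Gromov--Witten invariants of all degrees is known in genus zero ([G1], [LLY]) and in genus one ([P], cf.\ [EP]).

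In genus $g\ge2$ the prediction ([BCOV], [YY], [HKQ]) consists of differential equations and of boundary conditions at the three singular points of the Picard--Fuchs equation. It has been proved for the quintic ([CGL1], [CGL2], [GJR], [CGYZ]; see [Le] and [CGYZ] for weighted hypersurfaces). There the third singular point has finite monodromy. For the two types of complete intersections in $\PP^5$ this monodromy is infinite. Huang, Klemm and Quackenbush [HKQ] predicted that the potentials of two cubics are nevertheless regular at this point, and that those of a quadric and a quartic have a single polar term. We prove both predictions in every genus.

Let $V\subset\PP^5$ be a smooth complete intersection $R_1=R_2=0$ of type $(3,3)$, resp.\ $(2,4)$. Put $d=3$, resp.\ $4$; $\kappa=9$, resp.\ $8$; and $\mu=3^6$, resp.\ $2^{10}$. With $\Theta=x\,d/dx$, the Picard--Fuchs operator of the mirror is
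\begin{equation}\label{pf}
\Theta^4-9x(3\Theta+1)^2(3\Theta+2)^2,\quad\text{resp.}\quad
\Theta^4-16x(4\Theta+1)(2\Theta+1)^2(4\Theta+3).
\end{equation}
In the notation of [LT], $x=(3\lambda)^{-6}$. Let $\V$ be the flat bundle with basis $\omega,\dots,\Theta^3\omega$ defined by (\ref{pf}). We regard a solution $f$ as the flat linear form on $\V$ taking $\omega$ to $f$. There is a flat symplectic form with $\langle\omega,\Theta\omega\rangle=\langle\omega,\Theta^2\omega\rangle=0$ and $\langle\omega,\Theta^3\omega\rangle=Y=\kappa/(1-\mu x)$.

Two independent local solutions $f_0,f_1$ form an {\it admissible pair} if they are orthogonal. For such a pair put $t=f_1/f_0$, $C=Y/(f_0^2(\Theta t)^3)$, and
\[
e_0=\omega/f_0,\quad e_1=\partial_te_0,\quad e_2=C^{-1}\partial_te_1,\quad e_3=\partial_te_2 .
\]
Then $\langle e_0,e_3\rangle=\langle e_2,e_1\rangle=1$, and $\langle e_i,e_j\rangle=0$ for $i+j\ne3$.

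Let $\mathbf T$ be the variety of bases $\ve_0,\dots,\ve_3$ of the fibers $\V_x$, $x\in\C-\{1/\mu\}$, which have this Gram matrix and satisfy $\ve_0=\omega$, $\ve_1\in\Theta\omega+\C\omega$ (cf.\ [AMSY]). Its fibers are torsors under a maximal unipotent subgroup of $Sp_4$. Its regular functions are the polynomials in the four generators of [YY] over $\C[x,(1-\mu x)^{-1}]$. Rescaling the $e_j$ gives a local section of $\mathbf T$, and we write $\F[f_0,f_1]$ for the restriction of a function $\F$ to this section.

At $x=0$ we use the pair $\varpi_0=1+O(x)$, $\varpi_1=\varpi_0\log x+O(x)$. Let $F_g(t)=\sum_{k\ge0}N_{g,k}e^{kt}$ be the genus $g$ Gromov--Witten potential of $V$; for $g=1$ the term of degree zero is $-(c_2\cdot H)t/24$. Finally put $\gamma_g=|B_{2g}|/(2g(2g-2))$.

\head{Theorem.}{\it For each $g\ge2$ there is a unique regular function $\F_g$ on $\mathbf T$ such that $\F_g[\varpi_0,\varpi_1]=\varpi_0^{2-2g}F_g(\varpi_1/\varpi_0)$. At $x=\infty$ it behaves as follows.

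{\rm (a)} For type $(3,3)$, take the solutions $f_0=x^{-1/3}(1+O(1/x))$ and $f_1=f_0\log x+O(x^{-4/3})$. Then $f_0^{2g-2}\F_g[f_0,f_1]$ is bounded.

{\rm (b)} For type $(2,4)$, take the solutions $f_0=x^{-1/4}(1+O(1/x))$ and $f_1=(-4x)^{-1/2}(1+O(1/x))$. Then
\[
f_0^{2g-2}\F_g[f_0,f_1]=2\gamma_g\,t^{2-2g}+O(1),\qquad t=f_1/f_0 .
\]}

Both pairs are admissible, since the product of their monodromy eigenvalues is not $1$.

To use the theorem we also need the conditions at finite $x$ which are familiar from the quintic, and we derive them along the way. Let $\mathbf a$ and $\mathbf b$ be the vector fields on $\mathbf T$ given by $\dot\ve_1=\ve_0$, $\dot\ve_3=\ve_2$ and by $\dot\ve_2=\ve_1$. Along the section of $(\varpi_0,\varpi_1)$ we have
\begin{equation}\label{hae}
\mathbf a\F_g=0,\qquad
\mathbf b\F_g=\tfrac12\varpi_0^{4-2g}(\Theta t)^2\Big(F''_{g-1}+\sum_{i=1}^{g-1}F_i'F'_{g-i}\Big).
\end{equation}
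At $x=1/\mu$ let $f_1=(1-\mu x)+\cdots$ be the period of the vanishing cycle, and let $f_0=1+\cdots$ be a holomorphic solution. Then
\begin{equation}\label{gap}
\F_g[f_0,f_1]=\gamma_g(\kappa f_1^2)^{1-g}+O(1).
\end{equation}

\head{Corollary.}{\it The theorem, {\rm(\ref{hae})} and {\rm(\ref{gap})} determine $\F_g$ from the potentials of lower genus, up to a polynomial in $x$ of degree at most $(2g-2)/d$. The mirror family thus yields $N_{g,k}$ for all $k$, provided $g\le12$ for type $(3,3)$ and $g\le48$ for type $(2,4)$.}

\medskip
We realize $V$ as a component of the fixed locus of a $\C^*$-action on a Fano manifold, whose invariants are polynomial in the Novikov variables. The manifold is chosen so that $x=\infty$ corresponds to finite values of these variables. The idea of deducing polynomiality from a larger space with a torus action comes from [CGL1], and a related localization on a blow-up appears in [FL]. The formalism of the next section is Givental's ([G2], [G3], cf.\ [CI]).

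\head{A method for changing frames.}
Let $M$ be a projective manifold with a $\C^*$-action. We use equivariant cohomology, with the equivariant parameter set to $1$. Let $\E$ be the module of power series in $z$ with coefficients in the even cohomology, over a ring containing the Novikov variables. It has the pairing $(a,b)=\int_Ma(-z)b(z)$.

For $2g-2+n>0$ let $\langle a_1,\dots,a_n\rangle_g$ be the generating series of the ancestor invariants with insertions $a_i(-\bar\psi_i)$. It vanishes when the total power of $z$ exceeds $3g-3+n$. If $M$ is Fano, it is a polynomial in the Novikov variables and the coefficients of the $a_i$.

A {\it frame} is a basis of $\E$, or of an orthogonal summand, whose Gram matrix does not depend on $z$. A basis with Gram matrix $G(z)$ becomes a frame when multiplied by
\begin{equation}\label{ortho}
(G(0)^{-1}G(z))^{-1/2}.
\end{equation}
To a frame $\{a_\alpha\}$ with dual frame $\{a^\alpha\}$ attach the tensor $\eta'=\sum a_\alpha(z)\otimes a^\alpha(z')$. Let $\eta$ be the tensor of a constant basis. The {\it correlators in the frame} are the sums over connected stable graphs, weighted by $1/|\mathrm{Aut}|$, with the ancestor invariants at the vertices and $(\eta'-\eta)/(z+z')$ on the edges. These sums are finite. Edge tensors add when such sums are composed, so any two frames are related by the same rule. Except in Lemma 1, we keep a constant basis of the odd cohomology.

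For a divisor class $p$, let $\partial_p$ multiply the Novikov monomial of $\beta$ by $p\cdot\beta$, and put $\nabla_p=z\partial_p+p\star$. The operator
\[
La=a+\sum_\alpha\Big\langle a,\frac{\phi^\alpha}{z-\psi}\Big\rangle_{0,2}\phi_\alpha,
\]
formed with descendants, preserves the pairing and satisfies $L\nabla_p=(z\partial_p+p)L$. Its Novikov coefficients are rational in $z$.

Let $Z$ be the fixed locus, with its invariants twisted by the inverse Euler class of the normal bundle. Identify $H^*(M)$ with $H^*(Z)$, and let $L^Z_\tau$ be the analogous operator of $Z$ at a point $\tau$. The following is Givental's localization formula (cf.\ [G2], [CGT]). We give the argument because our orbits are not isolated.

\head{Lemma 1.}{\it Expand $L$ at $z=0$. There is an even class $\tau$, vanishing with the Novikov variables, such that $\rho=(L^Z_\tau)^{-1}L$ is a power series in $z$. In the frame which $\rho$ takes to a constant basis, the correlators are the ancestor invariants of $Z$ at $\tau$, with the insertions $\rho a_i$ and any number $k$ of insertions $z(\rho1-1)$, weighted by $1/k!$.}

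\medskip\noindent{\it Proof.}
Apply virtual localization [GP] to the descendant invariants. In a fixed stable map, call a maximal connected union of components mapping to $Z$ a vertex. The other components form chains of rational curves covering orbits. The torus acts non-trivially on the smoothing of a node between a vertex and a chain. Hence each fixed component of the moduli space is, up to a finite group, a fiber product over $Z$ of spaces of vertices and of chains. Its contribution is the product of theirs, with a factor $1/(-\psi-\psi')$ at each such node.

Retain the vertices which survive when the map is forgotten and the curve is stabilized. The rest consists of genus zero pieces of three kinds: those attached at one point with no marking, those attached at one point with one marking, and those attached at two points. Compare them with the localization of
\begin{equation}\label{three}
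zL1-z,\qquad La,\qquad \frac{(L(z)\otimes L(z'))\eta-\eta}{z+z'} .
\end{equation}
These are the genus zero series with one or two points carrying $1/(z-\psi)$ and $1/(z'-\psi)$. In the second series, the other insertion is the descendant corresponding to the ancestor insertion $a$. If the point carrying $1/(z-\psi)$ lies on a vertex, then $\psi$ is nilpotent and only negative powers of $z$ occur. Otherwise the contribution is a power series in $z$. So the three kinds of pieces contribute the non-negative parts $[\ \cdot\ ]_+$ of (\ref{three}).

The same comparison identifies the negative parts of $zL1$ and $La$ with the genus zero one-point and two-point functions of $Z$ at $[zL1-z]_+$. That is, $zL1$ lies on the Lagrangian cone of $Z$, and $La$ is tangent to the cone there. By [G3] this tangent space is $L^Z_\tau H^*(Z)[[z]]$ for some $\tau$, which proves the first statement.

The formula of Kontsevich and Manin ([KM], [G2]) converts descendants of $Z$ into ancestors at $\tau$ by applying $[(L_\tau^Z)^{-1}\,\cdot\,]_+$, after the dilaton shift. It turns the three contributions into $z(\rho1-1)$, $\rho a$ and $((\rho\otimes\rho)\eta-\eta)/(z+z')$. This is the asserted change of frame. $\square$

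\medskip
In particular $\E$ is an orthogonal sum of $\nabla$-stable summands, one for each component of $Z$.

\head{Two Fano manifolds.}
Write $(y)_k=\prod_{j\le k}(y+jz)/\prod_{j\le0}(y+jz)$ for $k\in\mathbf Z$.

For type $(3,3)$, let $M$ be the blow-up of $\PP^6$ along $V\subset\PP^5$, with $\C^*$ scaling the last coordinate. Let $E$ be the exceptional class, and put $h=3H-E$ and $P=H+1-E$. The nef cone is spanned by $H$ and $h$, and $-K_M=H+2h$ is ample. The fixed locus consists of a point, the strict transform of $\PP^5$, and a copy of $V$. On this copy $P=0$, and the normal bundle has Chern roots $H+1,\ 2H-1,\ 2H-1$.

The manifold $M$ is given by $R_i=y_0y_i$, $i=1,2$, in a toric orbifold. This orbifold has six coordinates of class $H$, and coordinates $y_0,\dots,y_3$ of classes $E,h,h,P$. Its orbifold points are not on $M$, and $3H$ is nef and comes from the coarse space. The equivariant mirror theorem [CCIT] gives
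\begin{equation}\label{I33}
L1=\sum_{m\ge0,\ 2m+n\ge0}Q^ms^n\frac{(3H)_{3m}^2}{(H)_m^6\,(h)_{2m+n}^2\,(P)_n\,(E)_{m-n}} .
\end{equation}
No change of variables is needed, since the series is $1+O(z^{-2})$. The Novikov ring is generated by $s$ and $Q_1=Q/s^2$.

For type $(2,4)$, deformation invariance allows us to take the quadric $R_1=0$ smooth. Over it form the fiber product of $\PP(\OO\oplus\OO(1))$ and $\PP(\OO\oplus\OO(3))$. Let $M$ be the hypersurface $y_1y_1'=y_0y_0'R_2$, with $\C^*$ scaling $y_1$ and $y_1'$ oppositely. The classes of $y_0,y_1,y_0',y_1'$ and of $M$ are
\[
A,\quad A'=A+H+1,\quad B,\quad B'=B+3H-1,\quad S=A+B+4H .
\]
The class $-K_M=A'+B'$ is base point free. It contracts only curves in $y_0=y_0'=0$, and this locus misses $M$. Hence $M$ is Fano. The fixed locus consists of two copies of the quadric and of $V=\{y_1=y_1'=0\}$. On $V$ we have $A=B=0$, and the normal bundle has Chern roots $H+1,\ 3H-1$. By [G1],
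\begin{equation}\label{I24}
e^{(s+s')/z}L1=\sum_{m,\ m+k,\ 3m+l\ \ge0}Q^ms^ks'^{\,l}
\frac{(2H)_{2m}\,(S)_{4m+k+l}}{(H)_m^6\,(A)_k\,(A')_{m+k}\,(B)_l\,(B')_{3m+l}} .
\end{equation}
We absorb the exponential into $L$, and accordingly add the scalar $\partial_p(s+s')$ to $p\star$.

Call polynomials in the divisor classes {\it ambient}. For type $(3,3)$ all even classes are ambient. For type $(2,4)$ the orthogonal complement is spanned by the {\it primitive} classes of the two quadrics.

The ambient part of $\E$ is generated by $1$ under the $\nabla_p$, over the polynomial Novikov ring. Indeed, apply a monomial in the operators $z\partial_p+p$ to (\ref{I33}) or (\ref{I24}), and expand at $z=\infty$. Since $M$ is Fano, the polynomial part is the same monomial in the $p$ plus terms of lower degree, which are removed by induction. Thus $L$ preserves the ambient part and its complement. So do $L_\tau^Z$ and $\rho$, by uniqueness of the factorization $L=L^Z_\tau\rho$. In particular $\tau$ is ambient.

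The ratios of consecutive coefficients in the two series give differential equations, such as
\begin{equation}\label{box}
\nabla_h^2\nabla_P1=s\nabla_E1 .
\end{equation}
At $z=0$ we obtain relations for the quantum product:
\begin{gather}
h^2P=sE,\qquad H^6(h^4E-\mu Q)=0;\label{r33}\\
AA'=sS,\qquad BB'=s'S,\qquad H^2(H^4A'B'^3-4QS^4)=0.\label{r24}
\end{gather}

By {\it the spectrum} we mean that of the algebra generated by the $p\star$. Suppose that it is a disjoint union of two closed sets over a local ring to which the $\partial_p$ extend. Then the corresponding splitting of $\E/z\E$ lifts uniquely to a $\nabla$-stable splitting of $\E$, which is orthogonal. To see this, choose $p$ whose eigenvalues separate the two sets. The equations $\Pi^2=\Pi$ and $[\nabla_p,\Pi]=0$ determine the projector order by order, and one only has to invert $\mathrm{ad}(p\star)$ on the off-diagonal blocks. The remaining assertions follow from uniqueness.

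Let $\Sigma$ be the part of (\ref{r33}), resp.\ (\ref{r24}), where all the classes appearing in the relations are non-zero. Let $\Sigma'$ be the part of (\ref{r24}) where only $H$ vanishes. Solving for the Novikov variables shows that both are irreducible, of dimension equal to the number of these variables.

For a series $\ell(z)$ with $\ell(0)\neq0$, and $g\ge2$, put
\[
\mathcal P_g(\ell)=\sum_{n\ge0}\frac{\ell(0)^{2-2g-n}}{n!}\int_{\overline M_{g,n}}\prod_{i=1}^n\psi_i\big(\ell(0)-\ell(-\psi_i)\big).
\]
This finite sum is the genus $g$ potential of a point.

\head{Lemma 2.}{\it The generic points of $\Sigma$ and $\Sigma'$ lie in the spectrum. Their summands have ranks $r=1$ and $r=2$. Over a differential extension of the function field, such a summand has an orthonormal basis $\xi_1,\dots,\xi_r$ with the following properties.

{\rm(i)} $\nabla_p\xi_i$ is $\xi_i$ times the eigenvalue of $p\star$. The vector $\sum\xi_i$ is ambient, and $\xi_1-\xi_2$ is primitive if $r=2$.

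{\rm(ii)} In any frame containing $\xi_i$, a correlator vanishes if one insertion is a multiple of $\xi_i$ and another is orthogonal to $\xi_i$. For $n\ge1$ and $g\ge2$, the correlator $\langle z\ell_1\xi_i,\dots,z\ell_n\xi_i\rangle_g$ is the derivative of $\mathcal P_g$ at $(\xi_i,1)$ in the directions $\ell_1,\dots,\ell_n$.}

\medskip\noindent{\it Proof.}
For type $(3,3)$, take the summand of the isolated fixed point. There $H$ and $h$ are units, so (\ref{r33}) puts it on $\Sigma$.

For type $(2,4)$, take the summand of the quadric $y_0=y_1'=0$. There $A,B',S$ are units, and (\ref{r24}) reduces to $H^2(H^4\cdot\text{unit}-Q/s)=0$. The ambient part is cyclic of rank five. So it consists of four conjugate simple points of $\Sigma$ and one simple point of $\Sigma'$. The primitive class is an eigenvector defined over the Novikov ring, and hence belongs to the last point. Its square is a non-zero multiple of the idempotent, because the pairing is non-degenerate. So it splits that idempotent into two, which are exchanged by a reflection of the quadric.

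In both cases the twisted theory of the fixed component is therefore semisimple at $\tau$. By Teleman's theorem [T], it has a frame of flat vectors as in (i), unique up to order and signs, in which its correlators are those of a disjoint union of points. By uniqueness we may assume that the reflection exchanges $\xi_1$ and $\xi_2$. The additional insertions of Lemma 1 move the argument of $\mathcal P_g$ to $(\xi_i,1)$, where $1$ is the unit of $M$. A change of frame on $\xi_i^\perp$ or on the odd classes does not affect (ii). Finally, the points found are generic points of $\Sigma$ and $\Sigma'$, since the Novikov variables are algebraically independent. $\square$

\head{Calculating the summand of $V$.}
Let $\E_V$ be the summand of $V$, of rank four, and let $\Pi$ be its projector. Let $D_p$ be $\nabla_p$ minus the eigenvalue of $p\star$ on $\E_V$. Let $\kk$ be an algebraic closure of the fraction field of $\C[[s]]$, resp.\ $\C[[s,s']]$. Define $\zeta,x,c,\nu$ by
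\begin{equation}\label{data}
\begin{array}{llll}
(3,3):& s=-\zeta(1+\zeta),& x=-Q/\zeta^5,& \nu=c^2=-1/(\zeta^2(1+2\zeta)),\\
(2,4):& \zeta=1-s+s',& x=-Q/\zeta^4,& \nu=-c^2,\quad c=1/\zeta .
\end{array}
\end{equation}
In the first line we take $\zeta=-1$ and $c=1$ at $s=0$.

Near the point of $\E_V$, the first relations in (\ref{r33}) and (\ref{r24}) express $P$, resp.\ $A$ and $B$, as series in $H$. Moreover $h=\zeta+O(H)$, resp.\ $S=4H/\zeta+O(H^2)$. The last relation becomes
\begin{equation}\label{local}
H^6(J(H)-\mu Q)=0,\qquad J=h^4E,\quad\text{resp.}\quad J=A'B'^3(4H/S)^4 .
\end{equation}
Here $J(0)=Q/x$, and setting $s=s'=0$ shows that $J'(0)\ne0$. Hence the coefficients of $\Pi$ lie in $\kk[x,(1-\mu x)^{-1}]$.

The components of
\[
I(x)=x^{H/z}\sum_{m\ge0}x^m\frac{((6-d)H)_{(6-d)m}\,(dH)_{dm}}{(H)_m^6}\in H^*(V)
\]
form a basis of solutions of (\ref{pf}). We claim that
\begin{equation}\label{restr}
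(\pm Q)^{H/z}L1|_V=e^{U/z}\,\Gamma\cdot\Phi\big(c\,I(x)\big).
\end{equation}
Here $U$ is independent of $Q$ and $z$, the series $\Gamma(H,z)$ is $1$ plus terms of positive total degree, and $\Phi=1+O(z)$ is a series of differential operators.

By Euler--Maclaurin summation,
\[
(y\pm1)_k=(\pm1)^k\exp\frac{G_\pm(y+kz,z)-G_\pm(y,z)}{z},
\]
where the power series $G_\pm$ begin in degree two. For type $(2,4)$, apply this to the factors with $A'$ and $B'$ in (\ref{I24}). The terms $G_\pm(y,z)$ give $\Gamma$. The terms $G_\pm(y+kz,z)$ give an operator $\Phi$ whose coefficients are polynomials in the $\partial_p$ over $\C$. The remaining sum over $k,l\ge0$ is $\zeta^{-4H/z-4m-1}$. This proves (\ref{restr}) with $U=0$.

For type $(3,3)$, treat the factors $(2H-1)_{2m}^2(H+1)_m$ in the same way. There remains
\[
\Psi=\sum_{n\ge0}\frac{s^n}{n!\,z^n(2X-1)_n^2(X+1)_{-n}},\qquad X=H+mz .
\]
With $\vartheta=s\,d/ds$, the series $u=z\vartheta\log\Psi$ satisfies $(2X-1+u+z\vartheta)^2u=s(X+1-u)$. Solving by powers of $s$ shows that $u\in s\C[[s,X,z]]$. Modulo terms of degree two in $X$ and $z$ we find
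\[
u=1+\zeta-5X\frac{\vartheta\zeta}{\zeta}-z\Big(\frac1\zeta+\frac1{1+2\zeta}\Big)\vartheta\zeta .
\]
On integrating, these terms give $U$, $x$ and $c$. The higher terms, with $X$ replaced by $z\Theta$, go into $\Phi$. This proves the claim.

Since $1$ generates the ambient part, (\ref{restr}) with $La$ in place of $L1$ defines a map $\sigma:\E\to\V[[z]]$. It vanishes on $\E_V^\perp$, and
\begin{equation}\label{sigma}
\sigma(1)=\Phi(c\,\omega),\qquad \sigma D_p=z\partial_p\sigma .
\end{equation}
Each coefficient of $\sigma(a)$, for a cohomology class $a$, lies in $\kk[x][\Theta]\,\omega$. We write $\sigma_f(a)$ for the value of a solution $f$ on $\sigma(a)$.

Filter $H^*(V)[[z]]$ by complex degree, with $\deg z=1$, and carry this to a filtration $\Fil^k$ of $\E_V$ by $\rho$. A twisted invariant of $V$ with $n$ insertions vanishes if their total degree exceeds $n$. If the degree is $n$, it is the untwisted invariant, multiplied for type $(2,4)$ by $(-1)^{k+g-1}$ in degree $k$. So, apart from a scalar exponential, $L_\tau^Z$ preserves the filtration, and its graded part is the untwisted operator of $V$.

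Compare the terms of lowest degree in (\ref{restr}) and in $L1=L_\tau^Z\rho1$. We find that $\rho1=c\varpi_0+\cdots$ on $V$, and that the untwisted operator is taken at $t=\varpi_1/\varpi_0$. It follows that $a\in\E_V$ lies in $\Fil^k$ exactly when $z^k$ divides $\sigma(a)$. We call $\sigma(a)\bmod z^{k+1}$ its {\it leading term}. By the quantum differential equation of $V$, the classes $1,H,H^2/\kappa,H^3/\kappa$ have leading terms $z^je_j$, where the $e_j$ belong to $(\varpi_0,\varpi_1)$.

The monodromy of (\ref{pf}) is Zariski dense in $Sp_4$ ([BH]), so $\V$ has only one rational flat bilinear form up to a scalar. Therefore
\begin{equation}\label{pair}
(\Pi a,\Pi b)=\theta(z)\,z^{-3}\langle\sigma(a)(-z),\sigma(b)(z)\rangle,
\end{equation}
where $\theta(z)$ has constant coefficients and $\theta(0)=\nu/c^2$.

A frame $a_0,\dots,a_3$ of $\E_V$ has {\it type} $\ve\in\mathbf T$ if $a_j\in\Fil^j$ has leading term a unit times $z^j\ve_j$. For any vectors with such leading terms, (\ref{pair}) shows that $G(0)$ is anti-triangular and invertible, and that $z^{i+j-2}$ divides $G_{ij}-G_{ij}(0)$. Hence (\ref{ortho}) does not change their leading terms, and produces a frame of type $\ve$.

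Put $\eta_\ve=\sum_j z^j\ve_j\otimes z'^{\,3-j}\ve_{3-j}$, and define $\eta_e$ in the same way from the $e_j$ of $(\varpi_0,\varpi_1)$. We {\it define} $\F_g(\ve)$ as a sum over stable graphs of genus $g$ without legs. An edge carries $(\eta_\ve-\eta_e)/(z+z')$. A vertex of genus $i$ and valence $n$ carries $\varpi_0^{2-2i-n}$ times the ancestor invariant of $V$ at $t$. This is a polynomial on the fibers of $\mathbf T$ with coefficients in $\C[[x]]$, and $\F_g[\varpi_0,\varpi_1]=\varpi_0^{2-2g}F_g$.

\head{Lemma 3.}{\it Take a frame of $\E_V$ of type $\ve$, together with any frame of $\E_V^\perp$. A correlator with insertions in $\Fil^1\oplus\E_V^\perp$ vanishes if one of them lies in $\Fil^2$. For $g\ge2$,
\begin{equation}\label{main}
\langle z\Pi1\rangle_g=(2-2g)\,\nu^{1-g}\,\F_g(\ve).
\end{equation}}

\noindent{\it Proof.}
Change from the frame of Lemma 1 to the given one. The edge tensor has a part in $\E_V\otimes\E_V$ of degree at least two, a part in $\E_V^\perp\otimes\E_V^\perp$, and a part with two odd classes. Odd classes of $V$ have degree $3/2$.

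In a graph, add up the numbers $\text{degree}-1$ over all insertions at vertices belonging to $V$. Each edge, each leg and each additional insertion of Lemma 1 contributes a non-negative amount. The graph vanishes if the total is positive. This proves the first statement.

It also shows that in (\ref{main}) only vertices of $V$, even classes and leading terms contribute. By the dilaton equation, the additional insertions multiply a vertex by $(c\varpi_0)^{2-2i-n}$, and the leg multiplies the sum by $2-2g$. The signs at the vertices and edges combine to $\theta(0)^{g-1}$. $\square$

\medskip
These are algebraic identities. So they hold for frames over any field containing the Novikov variables, $\zeta$ and $c$.

The vectors $D_H^j\Pi1$ have leading terms $cz^j\Theta^j\omega$. Hence frames of every type exist over the local ring of each point $x\ne1/\mu$ of the affine line over $\kk$. In such a frame the left side of (\ref{main}) is regular, because $M$ is Fano. Thus $\F_g$ is a regular function on $\mathbf T$. The section of $(\varpi_0,\varpi_1)$ is Zariski dense in $\mathbf T$, since the monodromy is dense in $Sp_4$. This gives the uniqueness in the theorem.

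Along $\mathbf b$, the derivative of the edge tensor is $z\ve_1\otimes z'\ve_1=(\varpi_0\Theta t)^2H\otimes H$. Along $\mathbf a$, it is a multiple of $1\otimes H^2+H^2\otimes1$. The divisor and string equations now give (\ref{hae}).

\head{The third singular point for two cubics.}
We prove (a). By (\ref{data}), $x=-Q_1(1+\zeta)^2/\zeta^3$. So $x=\infty$ is the second root $\zeta=0$ of the equation $s=0$. We work over $\OO=\overline{\C(Q_1)}[[\zeta]]$, which contains the polynomial Novikov ring.

The module $\Fil^k$ is spanned by the $z^iD_H^j\Pi1$ with $i+j\ge k$. Hence the filtration and the leading terms are defined over $\C(Q_1,\zeta,c)$, and we may use them over the fraction field of $\OO$.

\smallskip
{\bf Step 1.} We show that $\Pi$ is regular at $\zeta=0$. There the point of $\E_V$ is $H=h=E=0$, $P=1$. From (\ref{r33}) we get $H^6(E^3-\mu Q_1P^2)=0$. Therefore a generic point of the spectrum which specializes to this point has $H=0$, and then
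\[
h(h-\zeta)(h+1+\zeta)=0 .
\]
We must exclude the root $h=0$. The other two roots are conjugate over $\C(Q_1,s)$, so each carries a summand of rank four. On $\Sigma$ put $y=P/E$. Then $E=\mu Q_1y^2$, $P=\mu Q_1y^3$ and $y(3P+2E-3)^2=s$, so $\Sigma$ contributes seven points. The even cohomology of $M$ has rank $15=7+4+4$. Hence $h=0$ does not occur, and $\Pi$ is regular.

\smallskip
{\bf Step 2.} We construct a regular frame of the type given by $(f_0,f_1)$. The derivation $\partial_h$ is $s\,\partial/\partial s$ at fixed $Q_1$, which is a unit times $\zeta\,\partial/\partial\zeta$. So $D_h=\nabla_h-\zeta$ commutes with multiplication by $\OO$ modulo $\zeta$. Each of $cf_0$, $\partial_ht$ and $C/\zeta$ is a unit of $\OO$. Put $D=D_h/\partial_ht$.

The vector $\Pi\nabla_P1$ has leading term $(1+\zeta)c\,\omega$. Dividing it by a unit, we get a regular vector $a_0$ with leading term $e_0$. By (\ref{box}), $D^2a_0$ is divisible by $\zeta$. Hence the vectors
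\[
a_0,\quad a_1=Da_0,\quad a_2=C^{-1}Da_1,\quad a_3=Da_2
\]
are regular. By (\ref{sigma}) their leading terms are $z^je_j$. By (\ref{pair}) their Gram determinant is a unit, so (\ref{ortho}) turns them into a frame over $\OO$.

\smallskip
Complete this frame by a frame of $\E_V^\perp$ over $\OO$. Then (\ref{main}) gives $\nu^{1-g}\F_g[f_0,f_1]\in\OO$. Since $\nu f_0^2$ is a unit, this is (a).

\head{A calculation of polar parts.}
For (b), and for (\ref{gap}), a second point of the spectrum meets the point of $\E_V$. We compute the resulting pole from the identity
\begin{equation}\label{kn}
\mathcal P_g\Big(\sum_{k\ge0}(2k+1)!!\,z^k\Big)=-\gamma_g .
\end{equation}
The left side is the integral over $\overline M_g$ of the class $K_{3g-3}$ of Kazarian and Norbury [KN]. They conjectured its value, and Yang and Zhang proved it ([YZ1], [YZ2]).

Let $\OO$ be a ring of power series in one variable over an algebraically closed field. Suppose that it contains the Novikov variables, which are algebraically independent over $\C$, and that the $\partial_p$ extend to it. Let $D$ be the combination of the $D_p$ corresponding to differentiation in that variable.

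\head{Lemma 4.}{\it Suppose that exactly one other point of the spectrum meets the point of $\E_V$ over the closed point of $\OO$. Suppose that it lies on $\Sigma$ or $\Sigma'$, with $r$ as in Lemma 2, and that the eigenvalue of $D$ on it has a simple zero. Let $(f_0,f_1)$ be an admissible pair such that $t$ is a uniformizer, $cf_0$ is a unit, and $C=-C_0/t+O(1)$ with $C_0\ne0$. Assume that $\sigma_f$ takes values in $\OO[[z]]$ for every solution $f$ orthogonal to $f_1$. Then
\[
f_0^{2g-2}\F_g[f_0,f_1]\equiv r\gamma_g\,(C_0t^2/r)^{1-g}\pmod{\OO}.
\]}

\noindent{\it Proof.}
The two points together define a summand of $\E$ over $\OO$. Let $\E_0$ be its ambient part, of rank five, and let $1_0$ be the component of $1$ in it. Put $\xi=r^{-1/2}\sum\xi_i$ and $\ell(a)=(\xi,a)$. Choose the coordinate $w$ on $\OO$, and rescale $D$ accordingly, so that $D\xi=w\xi$. Then
\begin{equation}\label{ell}
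\ell(Da)=(w+z\partial_w)\ell(a).
\end{equation}

\smallskip
{\bf Step 1.} We construct a regular frame. The linear forms $\pi_0=\sigma_{f_0}$ and $\pi_1=(\sigma_{f_1}-t\sigma_{f_0})/z$ are regular, because $\sigma(a)$ is a multiple of $\omega$ modulo $z$. Evaluating them on $1_0$ and $D1_0$ shows that they map $\E_0$ onto $\OO[[z]]^2$.

Let $k_0,k_1\in\E_0$ represent these forms, and let $K$ be their span. By (\ref{pair}), $k_0$ and $k_1$ lie in $\E_V$, and their images under $\sigma$ are multiples of $z^3e_3$ and $z^2e_2$. So $K$ is an isotropic direct summand contained in $\Fil^2$. Its orthogonal $K^\perp$ in $\E_0$ is the common kernel of $\sigma_{f_0}$ and $\sigma_{f_1}$, and is $D$-stable.

The module $K^\perp/K$ has rank one. It has a generator $b$ over $\OO$ with $Db=wb$, found by one integration. By (\ref{ell}), $\ell(b)$ does not depend on $w$. After enlarging the field of constants of $\OO$, we may therefore assume that $\xi$ is defined over the fraction field of $\OO$, and that $b\in K^\perp$ has $\ell(b)=1$. If $r=2$, the same argument in the primitive part shows that $\xi_1-\xi_2$ is regular.

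Choose $a_0,a_1\in\E_0$ dual to $k_0,k_1$, orthogonal to $b$, and spanning an isotropic submodule. Then $(a_0,a_1,b,k_1,k_0)$ is a frame over $\OO$. Complete it to a frame of $\E$ over $\OO$, which contains $(\xi_1-\xi_2)/\sqrt2$ if $r=2$.

Over the fraction field there is a second frame $(a_0',a_1',\xi,k_1,k_0)$ of $\E_0$, with $a_i'\in\E_V$. Its part in $\E_V$ has the type given by $(f_0,f_1)$. Since $a_i-a_i'\in K^\perp$ and $b-\xi\in K$, the edge tensor between the two frames lies in $K\otimes K^\perp+K^\perp\otimes K$. By Lemma 3, every graph with an edge and with legs in $z\E_0$ vanishes. So the correlators with insertions in $z\E_0$ agree in the two frames, and they lie in $\OO$.

Insert $z1_0$, and use Lemmas 2 and 3 and the homogeneity of $\mathcal P_g$. We get
\begin{equation}\label{sum}
\nu^{1-g}\F_g[f_0,f_1]+r^g\,\mathcal P_g(\ell(1))\in\OO .
\end{equation}
Next let $a\in\E_0$ satisfy $\pi_0(a)\equiv0\bmod z$, so that $z\Pi a\in\Fil^2$. Inserting copies of $za$ shows that
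\begin{equation}\label{der}
\text{all derivatives of positive order of $\mathcal P_g$ at $\ell(1)$ in the direction $\ell(a)$ lie in $\OO$.}
\end{equation}

\smallskip
{\bf Step 2.} We find the polar part of $\ell$. Complete $f_0,f_1$ to a symplectic basis of solutions by dual vectors $f_0^*,f_1^*$. For $a\in\E_0$, the pairing $(b,a)=\ell(a)+(\Pi b,\Pi a)$ is regular. By (\ref{pair}), the last term is, up to sign,
\[
\theta(z)z^{-3}\big(\sigma_{f_0^*}(b)(-z)\,\sigma_{f_0}(a)+\sigma_{f_1^*}(b)(-z)\,\sigma_{f_1}(a)\big).
\]
The first product is regular, since $f_0^*$ is orthogonal to $f_1$. As $\sigma_{f_1}(a_1)=z$, it follows that $\ell(a)\equiv z^{-1}\sigma_{f_1}(a)\ell(a_1)$ modulo $\OO((z))$.

We have $Da_1\in K^\perp$, so $(w+z\partial_w)\ell(a_1)$ is regular. The series
\[
\Xi=\sum_{k\ge0}(2k-1)!!\,z^kw^{-2k-1}
\]
satisfies $(w+z\partial_w)\Xi=1$. If $w+z\partial_w$ takes a series to a regular one, then the first singular coefficient of that series has a simple pole. Subtracting multiples of $\Xi$ successively, we obtain a series $\alpha(z)=\alpha_0+\alpha_1z+\cdots$, independent of $w$, such that
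\begin{equation}\label{polar}
\ell(a)\equiv\alpha(z)\,z^{-1}\sigma_{f_1}(a)\,\Xi\pmod{\OO((z))}.
\end{equation}

Put $n=\alpha_0cf_1$. By (\ref{polar}), $\ell(1)|_{z=0}=nw^{-3}+O(w^{-1})$. The function
\[
(1_0,D^31_0)|_{z=0}=\nu f_0^2C(\partial_wt)^3+w^3\ell(1)^2|_{z=0}
\]
is regular. Cancellation of its simple poles gives $n^2=\nu C_0f_1^2$. In particular $\alpha_0\neq0$.

\smallskip
{\bf Step 3.} Since $(\pi_0,\pi_1)$ is surjective, there is $v\in\E_0$ with $\sigma_{f_0}(v)=cf_0$ and $\sigma_{f_1}(v)=n/\alpha(z)$. By (\ref{polar}), after adding a multiple of $b$ to $v$ we have exactly
\[
\ell(v)=nw^{-3}\sum_{k\ge0}(2k+1)!!\,(z/w^2)^k .
\]
The vector $a=v-1_0$ satisfies the hypothesis of (\ref{der}). At $z=0$, $\ell(a)$ has at most a simple pole, while $\ell(1)$ has a double pole. Hence the Taylor series of $\mathcal P_g(\ell(1)+\ell(a))$ converges $w$-adically, and (\ref{der}) gives $\mathcal P_g(\ell(1))\equiv\mathcal P_g(\ell(v))$ modulo $\OO$.

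The function $\mathcal P_g$ has degree $2-2g$, and it has weight $3g-3$ when the coefficient of $z^k$ is given weight $k$. So (\ref{kn}) gives $\mathcal P_g(\ell(v))=-\gamma_gn^{2-2g}$. Substitute this in (\ref{sum}), and use that $\nu f_0^2$ is a unit. $\square$

\head{The two gaps.}
For (\ref{gap}), take $\OO=\kk[[1-\mu x]]$. By (\ref{local}), the only point meeting that of $\E_V$ is the root of $J(H)=\mu Q$. It lies on $\Sigma$, and $H$ has a simple zero on it. The solutions orthogonal to the vanishing period are the holomorphic ones, and for these $\sigma_f$ is regular. Lemma 4 applies with $r=1$ and $C_0=\kappa$.

For (b), take $\OO=\overline{\C(Q,s)}[[\zeta]]$, with $s'=\zeta+s-1$. Near $A=B=H=0$, the first two relations in (\ref{r24}) express $A$, $B$ and $H$ as series in $S$:
\[
A=sS+O(S^2),\qquad B=-s'S+O(S^2),\qquad 4H=S\big(\zeta+uS+O(S^2)\big).
\]
At $\zeta=0$ we have $u=s^2-s'^2\ne0$. The third relation is then $H^2S^4$ times a unit. So, besides the point $S=0$ of $\E_V$, there is only the point $S=-\zeta/u+\cdots$, and it lies on $\Sigma'$. The eigenvalue $B/s'$ of $D$ has a simple zero on it.

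Since $x=-Q/\zeta^4$, the function $cf_0$ is a unit and $t$ is a uniformizer. The solutions orthogonal to $f_1$ are spanned by the three series beginning with $x^{-1/4}$, $x^{-1/2}$ and $x^{-3/4}$. For these $f/\zeta$ is a power series in $\zeta$. The coefficients of $\Phi$ are polynomials in the $\partial_p$ over $\C$, so $\sigma_f(1)=\Phi(f/\zeta)$ is regular. By (\ref{sigma}), so is every $\sigma_f(a)$.

Finally, $\Theta t=-t/4+\cdots$, and therefore $tC=-64Y/f_1^2+\cdots=-2+\cdots$. Lemma 4 with $r=C_0=2$ gives (b). This completes the proof of the theorem.

\head{Computing the invariants.}
Consider the difference of two regular functions on $\mathbf T$ which satisfy (\ref{hae}), (\ref{gap}) and the condition at infinity. It is annihilated by $\mathbf a$ and $\mathbf b$ on a Zariski dense section, hence everywhere. These fields generate the Lie algebra of the unipotent group, so the difference depends only on $x$. By (\ref{gap}) it is a polynomial, and by the theorem its degree is at most $(2g-2)/d$. It is fixed by the $N_{g,k}$ with $k\le(2g-2)/d$.

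The number $N_{g,0}$ is known ([FP]). It remains to see that the Gopakumar--Vafa invariants $n_{g,k}$ vanish for $1\le k\le(2g-2)/d$ in the stated range; the $N_{g,k}$ are then given by lower genera.

For type $(2,4)$, the Castelnuovo bound says that $n_{g,k}=0$ for $g>k^2/16+k/2+1$ ([AFKPS], cf.\ [DRS]). This covers $k\le23$, and hence $g\le48$.

For type $(3,3)$ and $g\le12$, we have $k\le7$. A Cohen--Macaulay curve of degree $k$ has arithmetic genus at most $\binom{k-1}2$. If $k\ge4$, a curve on $V$ is not planar, and the bound improves to $\binom{k-2}2$ ([N]). Thus every curve of degree $k\le7$ on $V$ has holomorphic Euler characteristic greater than $-3k/2$. The series of stable pairs, and hence its logarithm, contains only exponents greater than $-3k/2$ in these degrees. The correspondence [PP] now gives $n_{g,k}=0$ for $2g-2\ge3k$, as in [LR]. This proves the corollary.

As an illustration we write out genus two. Put $X=\mu x/(1-\mu x)$, $e=\chi(V)/24$, $p=(2X-c_2\cdot H)/24$, and
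\[
u_1=\Theta\log(f_0^2\Theta t),\qquad u_2=\frac{\Theta^2f_0-u_1\Theta f_0}{f_0},\qquad u_3=\Theta u_2+(u_1-X)u_2 .
\]
The genus one formula of [P] is $\Theta F_1=(e-1)\Theta\log\varpi_0-u_1/2+p$. Integrating (\ref{hae}) gives
\[
Y\F_2=\frac{e(e-1)}2u_3+e\Big(p-\frac{u_1}2\Big)u_2-\frac5{24}u_1^3+\frac{X+4p}8u_1^2-\frac{2\Theta p+2p^2-\delta X}4u_1+R(X).
\]
The polynomial $R$ is determined by $N_{2,0}=\chi/5760$, by (\ref{gap}) and by the theorem. It is recorded in Table 1, with the resulting value of $N_{2,1}$. Each line contributes $1/240$ to $N_{2,1}$, so the condition at infinity returns the numbers of lines found in [LT].

\begin{center}
{\bf Table 1. Genus two}\\[6pt]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|c|c|}\hline
Type&$\chi$&$c_2\cdot H$&$\delta$&$R(X)$&$240N_{2,1}$\\ \hline
$(3,3)$&$-144$&$54$&$\frac49$&$-\frac9{40}-\frac{2111}{2160}X-\frac{11}{810}X^2+\frac1{240}X^3$&$1053$\\
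$(2,4)$&$-176$&$56$&$\frac7{16}$&$-\frac{11}{45}-\frac{2129}{1440}X-\frac{61}{4608}X^2+\frac1{240}X^3$&$1280$\\ \hline
\end{tabular}
\end{center}

\head{Extrapolations.}
The theorem holds in every genus, but for large $g$ it leaves $\lfloor(2g-2)/d\rfloor$ constants which we do not determine from the mirror family. For two cubics, the expected vanishing of $n_{g,k}$ for $g>k^2/18+k/2+1$ would extend the corollary to $g\le27$.

We have not obtained the behavior at infinity for the types $(2,2,3)$ and $(2,2,2,2)$. In the analogous Fano manifolds, the summands which meet $\E_V$ there are not semisimple, so neither of our two arguments applies.

\begin{center}{\bf References}\end{center}
{\small\parindent=0pt\parskip=2pt

[AFKPS] S. Alexandrov, S. Feyzbakhsh, A. Klemm, B. Pioline, T. Schimannek, Quantum geometry, stability and modularity, Commun. Number Theory Phys. 18 (2024).

[AMSY] M. Alim, H. Movasati, E. Scheidegger, S.-T. Yau, Gauss--Manin connection in disguise: Calabi--Yau threefolds, Comm. Math. Phys. 344 (2016).

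[BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes, Comm. Math. Phys. 165 (1994).

[BH] F. Beukers, G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, Invent. Math. 95 (1989).

[CCIT] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, Some applications of the mirror theorem for toric stacks, Adv. Theor. Math. Phys. 23 (2019).

[CGL1] H.-L. Chang, S. Guo, J. Li, Polynomial structure of Gromov--Witten potential of quintic 3-folds, Ann. of Math. 194 (2021).

[CGL2] H.-L. Chang, S. Guo, J. Li, BCOV's Feynman rule of quintic 3-folds, arXiv:1810.00394.

[CGT] T. Coates, A. Givental, H.-H. Tseng, Virasoro constraints for toric bundles, Forum Math. Pi 12 (2024).

[CGYZ] H.-L. Chang, S. Guo, L. You, H. Zhang, Conifold gap for the quintic threefold, arXiv:2609.13921.

[CI] T. Coates, H. Iritani, A Fock sheaf for Givental quantization, Kyoto J. Math. 58 (2018).

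[DRS] V. Di Gennaro, A. Rapagnetta, P. Sabatino, The genus of a curve on Calabi--Yau threefolds, arXiv:2610.25065.

[EP] D. Eriksson, M. Pochekai, Genus one mirror symmetry for intersection of two cubics in $\PP^5$, arXiv:2410.08897.

[FL] H. Fan, Y.-P. Lee, Towards a quantum Lefschetz hyperplane theorem in all genera, Geom. Topol. 23 (2019).

[FP] C. Faber, R. Pandharipande, Hodge integrals and Gromov--Witten theory, Invent. Math. 139 (2000).

[G1] A. Givental, A mirror theorem for toric complete intersections, Progr. Math. 160 (1998).

[G2] A. Givental, Gromov--Witten invariants and quantization of quadratic Hamiltonians, Mosc. Math. J. 1 (2001).

[G3] A. Givental, Symplectic geometry of Frobenius structures, in: Frobenius manifolds, Vieweg, 2004.

[GJR] S. Guo, F. Janda, Y. Ruan, Structure of higher genus Gromov--Witten invariants of quintic 3-folds, arXiv:1812.11908.

[GP] T. Graber, R. Pandharipande, Localization of virtual classes, Invent. Math. 135 (1999).

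[HKQ] M.-x. Huang, A. Klemm, S. Quackenbush, Topological string theory on compact Calabi--Yau: modularity and boundary conditions, Lecture Notes in Phys. 757 (2009).

[KM] M. Kontsevich, Yu. Manin, Relations between the correlators of the topological sigma-model coupled to gravity, Comm. Math. Phys. 196 (1998).

[KN] M. Kazarian, P. Norbury, Polynomial relations among kappa classes on the moduli space of curves, arXiv:2112.11672.

[Le] P. Lei, Higher-genus Gromov--Witten theory of one-parameter Calabi--Yau threefolds I: Polynomiality, arXiv:2409.11659.

[LLY] B. Lian, K. Liu, S.-T. Yau, Mirror principle I, Asian J. Math. 1 (1997).

[LR] Z. Liu, Y. Ruan, Castelnuovo bound and higher genus Gromov--Witten invariants of quintic 3-folds, arXiv:2210.13411.

[LT] A. Libgober, J. Teitelbaum, Lines on Calabi--Yau complete intersections, mirror symmetry, and Picard--Fuchs equations, Internat. Math. Res. Notices (1993).

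[N] U. Nagel, Non-degenerate curves with maximal Hartshorne--Rao module, Math. Z. 244 (2003).

[P] A. Popa, The genus one Gromov--Witten invariants of Calabi--Yau complete intersections, arXiv:1007.3534.

[PP] R. Pandharipande, A. Pixton, Gromov--Witten/Pairs correspondence for the quintic 3-fold, J. Amer. Math. Soc. 30 (2017).

[T] C. Teleman, The structure of 2D semi-simple field theories, Invent. Math. 188 (2012).

[YY] S. Yamaguchi, S.-T. Yau, Topological string partition functions as polynomials, JHEP 07 (2004).

[YZ1] D. Yang, Q. Zhang, On the Hodge--BGW correspondence, Commun. Number Theory Phys. 18 (2024).

[YZ2] D. Yang, Q. Zhang, On a new proof of the Okuyama--Sakai conjecture, arXiv:2303.09243.

}
\end{document}
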